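\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Lem}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{Cor}{Corollary}
\newcommand{\Ot}{\tilde O}

\title{Shortest Paths in Planar Graphs with Short, Possibly Negative,\\ Integer Lengths in $O(n)$ Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We compute single-source distances in an $n$-vertex planar directed graph with positive and negative integer lengths, or detect a negative cycle, in deterministic $O(n)$ time. The lengths must be polynomially bounded and shorter than a machine word by a factor of $(\log\log n)^{O(1)}$. The best previously published bound was $O(n\log n)$, even for lengths in $\{-1,0,1\}$. The result extends to embedded graphs of genus up to $n/\log^{O(1)}n$.
\end{abstract}

\section{Introduction}
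In a planar directed graph with non-negative lengths, single-source shortest path (SSSP) distances can be found in linear time~\cite{HKRS}. Negative lengths have always cost more. For real lengths, the $O(n^{3/2})$ bound of Lipton, Rose, and Tarjan~\cite{LRT} was lowered to $O(n\log^3n)$ by Fakcharoenphol and Rao~\cite{FR}, to $O(n\log^2n)$ by Klein, Mozes, and Weimann~\cite{KMW}, and to $O(n\log^2n/\log\log n)$ by Mozes and Wulff-Nilsen~\cite{MW}, who pointed to the gap between their bound and the linear lower bound. Karczmarz~\cite{Kar} obtained $O(n\log(nU))$ time for integer lengths of at least $-U$. Najar and Zabokritskiy~\cite[Corollary~S1.2]{NZ} recently reached $O(n\log n)$ for real lengths.

We close the gap for short integer lengths. On a RAM with $w$-bit words, we give a deterministic $O(n)$ time algorithm for lengths of absolute value at most $U\le n^{O(1)}$, provided that
\begin{equation}\label{eq:short}
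\log U\le w/(\log\log n)^c,
\end{equation}
where $c$ is an absolute constant. For the usual $w=\Theta(\log n)$, this allows $U$ up to $n^{1/(\log\log n)^c}$. For slightly longer words, it allows all polynomially bounded lengths. The algorithm also detects negative cycles. It tolerates $n/\log^{O(1)}n$ edges that violate planarity or~\eqref{eq:short}, so it covers surfaces of high genus; bounded genus was suggested as a direction in~\cite{MW}. We do \emph{not} improve the bound of~\cite{NZ} for arbitrary real lengths.

As Italiano et al.~\cite{INSW} did for minimum cuts, we divide the graph into regions of polylogarithmic size. Between regions, we solve the problem in time nearly linear in the number of boundary vertices, a task proposed by Karczmarz~\cite{Kar}. Inside regions, we run the multiple-source algorithm of Das, Kipouridis, Probst Gutenberg, and Wulff-Nilsen~\cite{DKPW} with many edges stored in each word, so that a run takes \emph{sublinear} time. Linear time for multiple-source shortest paths with unit lengths was achieved, by a different method, by Eisenstat and Klein~\cite{EK}.

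Section~\ref{sec:defs} collects definitions and known tools. Section~\ref{sec:old} recalls the algorithm of~\cite{MW}, and Section~\ref{sec:new} presents ours. Section~\ref{sec:concl} says what remains open.

\section{Definitions and Basic Results}\label{sec:defs}
We use a word RAM with $w\ge\log n$ and the usual arithmetic, shift, and Boolean instructions. We assume that $n$ is large and that the input has $O(n)$ edges, and we put $L=\log\log n$.

A directed edge is called a \emph{dart}. Its length is $l(e)$, and $d_H(u,v)$ is the distance in $H$. A \emph{symmetric} plane graph is an undirected plane graph in which each edge carries two opposite darts, each with its own length. Its components are strongly connected.

For a \emph{price function} $p$ on the vertices, the \emph{reduced length} of a dart is $l_p(u,v)=p(u)+l(u,v)-p(v)$. We call $p$ \emph{feasible} if all reduced lengths are non-negative. Given a feasible $p$, SSSP in a planar graph takes linear time~\cite{HKRS}. For general graphs we use the following result; see also~\cite{BNW,Li}.

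\begin{Lem}[Haeupler, Jiang, and Saranurak~\cite{HJS}]\label{lem:general}
Given a source in a directed graph with $m$ darts and integer lengths in $[-W,W]$, a deterministic algorithm finds all distances from the source, or a negative cycle, in $m\log^{O(1)}m\cdot\log(mW)$ time.
\end{Lem}

A \emph{fan} of a plane graph is a sequence of vertices $x_1,\ldots,x_t$, its \emph{terminals}, together with a crossing-free drawing of a new vertex $o$, its \emph{hub}, and of edges $ox_1,\ldots,ox_t$ in clockwise order around $o$. A vertex may occur $O(1)$ times. The restriction of a fan to a component is again a fan.

A matrix is \emph{Monge} if $M_{ij}+M_{i'j'}\le M_{ij'}+M_{i'j}$ whenever $i<i'$ and $j<j'$. Adding constants to rows or columns preserves this. The row of the topmost minimum of a column is then non-decreasing in the column, and all these minima can be found with $O(\text{rows}+\text{columns})$ accesses~\cite{SMAWK}.

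\begin{Lem}[\cite{FR}]\label{lem:blocks}
In a connected symmetric plane graph without negative cycles, the ordered pairs of distinct positions in a fan of size $t$ can be covered by \emph{blocks} $I\times J$ with $\sum(|I|+|J|)=O(t\log t)$, such that the distance matrix of every block is Monge.
\end{Lem}
\begin{proof}
Split the fan into halves $I$ and $J$, take $I\times J$ and $J\times I$ with their columns reversed, and recurse on the halves. Two paths whose ends alternate around the hub must meet. Exchanging their tails gives the Monge inequality.
\end{proof}

We need two forms of planar decomposition. The first is that of Frederickson~\cite{Fre}, which can be computed in linear time~\cite{Goo,KMS}. For any $\rho$, the $m$ edges of a planar multigraph can be partitioned into $O(1+m/\rho)$ sets of at most $\rho$ edges, so that there are $O(m/\sqrt\rho)$ pairs consisting of a set and a vertex that it shares with another set. We call this a \emph{$\rho$-division}. The second is the decomposition tree of Klein, Mozes, and Sommer, which we apply to the dual triangulation and state in primal terms.

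\begin{Lem}[\cite{KMS}]\label{lem:tree}
For a $3$-connected cubic plane graph $G$ with $n$ vertices, one can compute in $O(n)$ time a binary tree of vertex sets with the following properties. The root is the whole vertex set, the children of a set partition it, and the leaves have constant size.
\begin{enumerate}
\item There are $O(\sqrt{|X|})$ edges between the children of $X$. They are listed in the order in which they are crossed by a simple closed curve that otherwise avoids $G[X]$.
\item Sizes drop by a constant factor every $O(1)$ levels.
\item For every sufficiently large $\rho\le n$, there are $O(n/\rho)$ maximal sets of size at most $\rho$, and $O(n/\sqrt\rho)$ edges join different ones. The edges leaving such a set $X$ form $O(1)$ fans of $G[X]$, one for each hole.
\end{enumerate}
\end{Lem}

We break ties by the planar case of the perturbation of Erickson, Fox, and Lkhamsuren~\cite{EFL}.

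\begin{Lem}\label{lem:unique}
For a symmetric plane graph with $m$ darts and integer lengths $l$, let $M=4m$. In $O(m)$ time we can find integer lengths $l'$ such that $0<l'(P)-M^2l(P)<M^2$ for every dart, non-trivial simple path, or simple cycle $P$. Under $l'$, in every subgraph without negative cycles, all cycles are positive and shortest paths are unique.
\end{Lem}
\begin{proof}
In each component, use a dual spanning tree to find integers $z(e)\in[-m,m]$, opposite on opposite darts, that sum to $1$ around every face but one. Put $l'(e)=M^2l(e)+M+z(e)$. The inequalities follow from $3m\le M+z(e)\le5m$, and they show that no simple cycle has $l'$-length zero.

Two distinct shortest paths with the same ends contain internally disjoint subpaths $P,Q$ with the same ends and $l'(P)=l'(Q)$. Then $M$ divides $z(P)-z(Q)$. But $|z(P)-z(Q)|$ is the number of faces on one side of the cycle $P\cup Q$, which is between $1$ and $m$.
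\end{proof}
Thus $l$ and $l'$ have the same negative simple cycles, and an $l$-distance is recovered from the $l'$-distance by dividing by $M^2$ and rounding down. If $p$ is feasible for $l$, then $M^2p$ is feasible for $l'$.

\section{The Algorithm of Mozes and Wulff-Nilsen}\label{sec:old}
The algorithm of~\cite{MW} divides the graph into $\log n/\alpha(n)$ regions and proceeds as follows.
\paragraph{Recursion:} A feasible price function is found for each region.
\paragraph{Distances inside regions:} Klein's multiple-source algorithm~\cite{Kle} gives the distances between the boundary vertices of each region.
\paragraph{Distances between regions:} Bellman-Ford runs on the boundary vertices, with each iteration sped up by the Monge property.
\paragraph{Completion:} Dijkstra's algorithm extends the result to all vertices.

\medskip
There are two obstacles to linear time. Bellman-Ford is quadratic in the number of boundary vertices, which forces large regions and deep recursion. Also, the multiple-source computation loses a logarithmic factor, which is still $\log\log n$ for regions of polylogarithmic size.

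\section{Improved Algorithm}\label{sec:new}
Let $r=\lceil\log^Cn\rceil$ for a constant $C$ fixed in Section~\ref{sec:top}. We allow a given set $E_0$ of at most $n/r^2$ \emph{exceptional} darts, with integer lengths of absolute value $n^{O(1)}$. We require only that $G-E_0$ be planar, with lengths bounded by some $U$ satisfying~\eqref{eq:short}. Let $s$ be the source.

Delete loops, stopping if one is negative, and keep only the shortest among parallel darts. Triangulate $G-E_0$ and make it symmetric by adding \emph{artificial} darts of length $\Omega=n^{O(1)}$, where $\Omega$ exceeds twice the sum of all other absolute lengths. This creates no negative cycle, and a distance is at least $\Omega/2$ exactly when it was infinite before. Next replace each vertex by a cycle with darts of length zero, and attach the darts of $E_0$ to arbitrary copies of their ends. Now $G-E_0$ is cubic and $3$-connected and has $O(n)$ vertices.

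Apply Lemma~\ref{lem:tree} to $G-E_0$. The maximal sets of size at most $r$ induce the \emph{regions}, except that we discard those containing $s$ or an end of an exceptional dart. Darts that lie in no region are \emph{explicit}, and their ends are \emph{boundary vertices}. There are $O(n/\sqrt r)$ of each. The boundary vertices of a region are the terminals of its $O(1)$ fans.

The number $\Omega$ is too long for our purposes, so inside regions we replace it by a sufficiently large $\Omega'=O(rU)$, and we make sure that $\Omega\ge\Omega'$. With either value, simple paths on $O(r)$ vertices are compared first by their number of artificial darts and then by their remaining length. Hence shortest paths are the same, and a distance is converted in constant time.

The algorithm has four stages, each taking $O(n)$ time.
\paragraph{Intra-region prices:} Find a feasible price function for every region (Section~\ref{sec:prices}).
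\paragraph{Intra-region boundary distances:} Represent the boundary distances of every region by implicit Monge matrices (Sections~\ref{sec:mssp} and~\ref{sec:holes}).
\paragraph{Inter-region boundary distances:} Find the distances from $s$ to all boundary vertices (Section~\ref{sec:top}).
\paragraph{Inter-region distances:} Extend these to all vertices (Section~\ref{sec:final}).

\subsection{Packed Graphs}\label{sec:packed}
The graphs in the first two stages have $O(r)$ darts. All numbers used for them are bounded by $Ur^{O(1)}$, so they fit in fields of $k=O(\log U+L)$ bits, with one code reserved for $\infty$.

Let $h=\lceil L^a\rceil$ for a constant $a$. We write $\Ot(\cdot)$ to hide factors $L^{O(1)}$ whose exponent does not depend on $a$. We choose $a$ so large that $\Ot(n/h^{1/4})=O(n)$. We then choose $c$ in~\eqref{eq:short} so large that $h^{O(1)}$ fields, for the fixed exponents needed below, fit in a word. We use at most $\log^2n$ bits of each word.

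A graph with at most $h^5$ darts and $O(1)$ numbers per dart and vertex occupies $O(1)$ words. Its \emph{shape} consists of its incidences and $O(1)$ flag bits per dart and vertex, and has $h^{O(1)}=o(\log n)$ bits. After $n^{o(1)}$ time spent on tables, each of the following \emph{operations} takes $\Ot(1)$ time by standard word-parallel methods:
\begin{itemize}
\item evaluating a fixed function of $O(1)$ shapes and indices, by table lookup;
\item copying and rearranging fields as dictated by such a function, by shifts and tabulated masks;
\item adding, subtracting, or comparing all fields at once, and collecting the outcomes as flags.
\end{itemize}
In particular, all distances in a graph with at most $h$ darts can be found in $\Ot(1)$ time by $O(\log h)$ min-plus squarings, and so can the presence of a negative cycle.

In a \emph{packed graph}, the darts are partitioned into \emph{packets} of at most $h$ darts, each stored as above. A vertex is a \emph{joint} if it lies in more than one packet or has been \emph{marked}. Only joints have individual records, which list their occurrences in packets. The \emph{cost} of the packing is the number of packets and joints plus the number of occurrences of joints. Using an $h$-division, a planar graph with $m$ darts and $t$ marked vertices can be packed in $O(m+t)$ time with cost $O(m/\sqrt h+t+1)$.

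\begin{Lem}\label{lem:dijkstra}
Given a packed graph of cost $\kappa$ with non-negative lengths and initial labels on some joints, the resulting distance labels of all vertices, and the tight darts, can be computed in packed form in $\Ot(\kappa)$ time.
\end{Lem}
\begin{proof}
Run Dijkstra's algorithm on the joints, using distances inside packets as edges. Each packet keeps tentative labels for its unsettled joints in one word. A heap holds the initial labels and the smallest tentative label of each packet. Settling a joint takes $\Ot(1)$ time for each packet containing it. At the end, $\Ot(1)$ time per packet gives the remaining labels and the tight darts.
\end{proof}

Contractions will leave packets nearly empty. The next lemma refills them without visiting individual darts.

\begin{Lem}\label{lem:repack}
Let a planar graph with $m$ darts be packed with cost $\kappa$. Suppose it has $t\ge1$ marked vertices, at least one in each component. In $\Ot(\kappa+m/\sqrt h)$ time it can be repacked with cost $O(m/\sqrt h+\kappa/h+t)$. The new location of any vertex can then be found from its old one in $\Ot(1)$ time.
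\end{Lem}
\begin{proof}
In each packet, form the classes of darts that are connected through non-joints. Merge classes that touch the same set of joints, and call the results \emph{parts}. The \emph{skeleton} is the bipartite incidence graph of parts and joints. It is planar: keep one class from each part, subdivide its darts, and contract everything in it but the joints.

A planar bipartite graph with $\beta$ vertices on one side, and distinct non-empty neighborhoods on the other side, has $O(\beta)$ vertices and edges. Applying this to each packet shows that the skeleton has size $O(\kappa)$. It is built in $\Ot(\kappa)$ time.

Take an $h^4$-division of the skeleton, and assign each part to a set containing one of its skeleton edges. The parts assigned to a set form a \emph{cluster} of at most $h^5$ darts, and there are $O(1+\kappa/h^4)$ clusters. Only $O(\kappa/h^2)$ parts were shared between sets, and each touches at most $2h$ joints. Hence there are $O(\kappa/h)$ pairs consisting of a cluster and a vertex that it shares with another cluster.

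Assemble the clusters with $O(1)$ operations per skeleton edge. Split each into packets by a tabulated $h$-division. This adds $O(m/\sqrt h)$ packets and occurrences of joints, each written in $\Ot(1)$ time. To follow a vertex, store the destination of each part and the packets of each cluster. The rest is a function of shapes.
\end{proof}
The skeleton also lets us split a packed planar graph into its components in $\Ot(\kappa)$ time, with total cost $O(\kappa)$ for those that contain a joint.

\subsection{Intra-region Boundary Distances}\label{sec:mssp}
The recursion in the next lemma is that of Das et al.~\cite{DKPW}. We contract only inside packets, and we arrange that the contracted graphs need no embedding. A \emph{port} is the position of an edge in the cyclic order around one of its ends. Ports are stored as flags.

\begin{Lem}\label{lem:mssp}
Let $H$ be a symmetric plane graph of bounded degree with $m$ darts, positive cycles,  and unique shortest paths. Suppose $H$ is packed with cost $\kappa$, together with its ports and a feasible price function. Given a fan of $t$ joints, after $\Ot(\kappa+m/\sqrt h+t)$ time we can report the distance between any two terminals in $\Ot(1)$ time.
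\end{Lem}
\begin{proof}
We treat each component separately and use reduced lengths. Subdivide the edge $ox_j$ by a source $s_j$ whose only dart goes to $x_j$ and has length zero. For $v\in H$, let $P_j(v)$ be the shortest path from $s_j$ to $v$.

\paragraph{Stable vertices.} Fix indices $i<i'$ and a vertex $v\in H$. By uniqueness, $P_i(v)$ and $P_{i'}(v)$ are disjoint until some vertex $x$ and coincide from there on. Their initial segments and the edges $os_i,os_{i'}$ form a simple closed curve $\gamma$. Its \emph{inside} is the side containing the angle at $o$ that runs clockwise from $s_i$ to $s_{i'}$. Call $v$ \emph{stable} for $[i,i']$ if it is neither on nor inside $\gamma$.

If $v$ is stable, all paths $P_j(v)$ with $i\le j\le i'$ have the same last dart. Indeed, for $i<j<i'$ the path $P_j(v)$ starts inside $\gamma$. So it meets one of the two initial segments, and by uniqueness it continues through $x$ to $v\ne x$.

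Moreover, $v$ is unstable for only $O(1)$ intervals in any family of intervals that overlap only at their ends. To see this, note that the paths $P_j(v)$, over all $j$, form a tree. Together with the edges $os_j$, this tree has $t$ faces, one for each angle at $o$. The closed inside of $\gamma$ is the union of the closed faces of the angles between $s_i$ and $s_{i'}$. The claim follows because $v$ lies on only $O(1)$ faces.

\paragraph{The recursion.} For an interval $I$ of indices, we have a packed planar graph $H_I$ on some of the vertices of $H$ and the sources $s_j$, $j\in I$. These sources are its marked vertices, apart from the terminals in the initial packing. We maintain two invariants.
\begin{enumerate}
\item Each dart of $H_I$ stands for a walk in $H$ with the same ends and length, and stores the ports at the two ends of this walk. Different darts entering a vertex have different ports there.
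\item For $j\in I$ and every non-source $v\in H_I$, the path $P_j(v)$ is a concatenation of such walks.
\end{enumerate}
We start with $I=[1,t]$ and $H$ with all sources added.

Using Lemma~\ref{lem:dijkstra}, compute and store the distances and shortest path trees in $H_I$ from the first, middle, and last source of $I$. Then recurse on each half $J=[i,i']$ of $I$ that has an interior index. The two halves share the middle index.

To construct $H_J$, first find the stable vertices for $J$. The vertex $x$ above is the nearest ancestor of $v$ in the tree of $s_i$, possibly $v$ itself, whose parent darts in the trees of $s_i$ and $s_{i'}$ differ. The path from $x$ to $v$ does not return to $\gamma$. Hence $v$ is stable exactly when $v\ne x$ and this path leaves $x$ on the outside of $\gamma$, which is determined by the cyclic order of three ports at $x$.

For each joint, record its two parent darts. Then $O(1)$ operations on the packet of its first parent dart either decide whether it is stable or name the nearest joint ancestor, whose status it inherits. A traversal of the resulting forest settles all joints. Another $O(1)$ operations per packet settle all other vertices.

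Now delete the sources outside $J$ and contract every stable non-joint $v$, as follows. Let $\pi(v)$ be its nearest uncontracted ancestor in the tree of $s_i$. Delete all darts entering contracted vertices. Replace each remaining dart $(v,y)$ by $(\pi(v),y)$, adding the length of the tree path from $\pi(v)$ to $v$. That length is the difference of two stored distances.

All darts at a non-joint lie in one packet, so this takes $O(1)$ operations per packet. The result is a minor of $H_I$, hence planar. Both invariants persist, because all paths $P_j(v)$, $j\in J$, end with the tree path from $\pi(v)$. Finally, mark only the sources of $J$ and apply Lemma~\ref{lem:repack}.

\paragraph{Time.} Let $\kappa_I$ be the cost of $H_I$, and let $u_J$ be the number of vertices of $H$ that are unstable for $J$. Every vertex of $H_J$ is unstable or was a joint of $H_I$, and has $O(1)$ entering darts. So $H_J$ has $O(u_J+\kappa_I)$ darts, and
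\[
\kappa_J=O\bigl((u_J+\kappa_I)/\sqrt h+|J|\bigr).
\]
On each level of the recursion, $\sum u_J=O(m)$ and $\sum|J|=O(t)$. The total cost $K_\ell$ of level $\ell$ therefore satisfies
\[
K_{\ell+1}=O(m/\sqrt h+t)+O(K_\ell/\sqrt h).
\]
As $h$ exceeds any constant, $K_\ell=O(\kappa+m/\sqrt h+t)$ for all $\ell$. There are $O(L)$ levels, and each takes $\Ot(\kappa+m/\sqrt h+t)$ time.

\paragraph{Queries.} To find the distance from $s_j$ to $v$, descend through the intervals containing $j$ until the distances from $s_j$ are stored. Whenever the current vertex $v$ is contracted, move to $\pi(v)$ and add the length of the tree path between them. Each level takes $\Ot(1)$ time.
\end{proof}

\subsection{Intra-region Price Functions}\label{sec:prices}
Lemma~\ref{lem:mssp} needs feasible prices. We find them bottom-up, by Bellman-Ford on separators as in~\cite{FR,KMW}. Processing a whole separator at once would take at least linear time per level. Since Lemma~\ref{lem:mssp} is sublinear, we can instead afford to process each separator in many small batches.

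\begin{Lem}\label{lem:prices}
In $O(n)$ total time we can find a negative cycle's existence in some region, or else a feasible price function for every region, with values in $[-rU,0]$.
\end{Lem}
\begin{proof}
Perturb the lengths in each region by Lemma~\ref{lem:unique}. For a subgraph $H$ without negative cycles, let $p_H(v)$ be the minimum length of a path in $H$ ending at $v$, the empty path included. This is a feasible price function. We compute it for $H=G[X]$, for the sets $X$ of Lemma~\ref{lem:tree}, from the maximal sets of size at most $h/3$ up to the regions.

Each of these smallest sets forms one packet, for which $p_H$ is found in $\Ot(1)$ time. Each edge between two such sets forms a packet of its own, and its ends are marked. Building the packets takes $O(n)$ time. They give a packing of every larger $G[X]$, of some cost $\kappa(X)$. Over any family of disjoint sets $X$, these costs sum to $O(n/\sqrt h)$.

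Consider a set $X$ whose children are done, and let $\lambda=h^{1/4}$. Cut the list of edges between the children into $O(\lambda)$ consecutive batches of $t=O(\sqrt{|X|}/\lambda)$ edges each. This is possible because $|X|>h/3$. Start with the disjoint union of the two children, and insert the batches one at a time.

Let $H$ be the current graph and $B$ the next batch. The arc of the separating curve that crosses $B$ avoids $H$. So the ends of the edges of $B$, taken along one side of the arc and back along the other, form a fan of $H$. Apply Lemma~\ref{lem:mssp} to it, using $p_H$.

Give each terminal $x$ the label $y(x)=p_H(x)$. In each \emph{round}, first relax all $H$-distances between terminals and then relax the darts of $B$. By Lemma~\ref{lem:blocks}, applied to each component, and by~\cite{SMAWK}, a round takes $\Ot(t)$ time.

If $H+B$ has no negative cycle, a shortest path uses each dart of $B$ at most once. Then after $2t+1$ rounds $y=p_{H+B}$ on the terminals, and a further round changes nothing. Conversely, if a round changes nothing, then no cycle through $B$ is negative. So $2t+2$ rounds decide whether there is a negative cycle. If there is none, then
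\[
p_{H+B}(v)=\min\Bigl\{p_H(v),\ \min_x\bigl(y(x)+d_H(x,v)\bigr)\Bigr\},
\]
where $x$ ranges over the terminals. We compute this in packed form by Lemma~\ref{lem:dijkstra}, using lengths reduced by $p_H$.

A batch takes $\Ot(\kappa(X)+|X|/\sqrt h+t^2)$ time, so $X$ takes $\Ot(\lambda\kappa(X)+|X|/\lambda)$ time. There are $O(L)$ levels of sets inside the regions. The total is $\Ot(n/h^{1/4})=O(n)$.

Finally, unpack the prices and undo the perturbation by rounding. A path of non-positive length uses no artificial dart. Hence the prices lie in $[-rU,0]$, and they are feasible with $\Omega$ as well as with $\Omega'$.
\end{proof}

\subsection{Dealing with Holes}\label{sec:holes}
Distances between different fans of a region need not be Monge. We use the solution of Mozes and Wulff-Nilsen, stated here for fans.

\begin{Lem}[{\cite[Section~4.4]{MW}}]\label{lem:holes}
Let $H$ be a connected symmetric plane graph with a feasible price function and two fans drawn without crossing each other. In linear time we can construct two plane graphs, each obtained by cutting $H$ open along a path, and each with a single fan consisting of the copies of the terminals of both fans. The distance in $H$ from a terminal of the first fan to one of the second is the minimum distance between their copies in the two graphs.
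\end{Lem}
In~\cite{MW} the terminals lie on two facial cycles. We obtain these by subdividing the edges at each hub and joining the new vertices in a cycle of very long edges, which we drop afterwards. The two paths are the leftmost and rightmost paths of one shortest path tree, which we compute in linear time by~\cite{HKRS}. The cut-open graphs are symmetric, have bounded degree, and inherit the prices of $H$.

For each component of each region, take the component with each of its fans, and the two graphs of Lemma~\ref{lem:holes} for each ordered pair of its fans. These graphs have total size $O(n)$, and their fans have total size $O(n/\sqrt r)$. Perturb each graph, pack it, and apply Lemma~\ref{lem:mssp}. This takes $O(n)+\Ot(n/\sqrt h)=O(n)$ time. Together with Lemma~\ref{lem:blocks}, we get a family of Monge blocks with the following properties, where entries are now converted back to the true lengths.
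\begin{enumerate}
\item Rows and columns are labeled by boundary vertices, and their total number is $\Ot(n/\sqrt r)$. Any entry can be read in $\Ot(1)$ time.
\item Every entry is the length of a walk in a region between the corresponding vertices.
\item Every finite distance in a region between distinct boundary vertices occurs as an entry.
\end{enumerate}

\subsection{Single-source Inter-region Boundary Distances}\label{sec:top}
Let $K$ be the graph on the $N=O(n/\sqrt r)$ boundary vertices that has the explicit darts and one \emph{block dart} for each entry of each block. A path in $G$ between boundary vertices splits into explicit darts and paths inside regions. No region has a negative cycle. Hence $K$ is strongly connected, it has a negative cycle exactly when $G$ does, and otherwise it has the same distances.

The graph $K$ is too dense for Lemma~\ref{lem:general}, so we replace each block by a sparse approximation, in the spirit of Thorup's portals~\cite{Tho}.

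\begin{Lem}\label{lem:sparse}
Let $A$ be a Monge matrix with $q=O(r)$ rows and columns in total, whose entries are non-negative integers bounded by $n^{O(1)}$ and can be read in $\Ot(1)$ time. In $\Ot(q\log n)$ time we can build an acyclic graph with a source for each row and a sink for each column, in which the distance from row $i$ to column $j$ lies in $[A_{ij},2A_{ij}]$.
\end{Lem}
\begin{proof}
Find the minimum $\mu_j$ of each column $j$ and the topmost row $z(j)$ attaining it. Put $B_{ij}=A_{ij}-\mu_j\ge0$. Fix a row $i$ and columns $j<j'$. If $z(j)\ge i$, the Monge property gives
\[
B_{ij'}-B_{ij}\ge B_{z(j),j'}-B_{z(j),j}\ge0.
\]
If $z(j')<i$, it gives
\[
B_{ij'}-B_{ij}\le B_{z(j'),j'}-B_{z(j'),j}\le0.
\]
Since $z$ is non-decreasing, each row of $B$ consists of two monotone pieces. So each set $\{j:B_{ij}\le x\}$ is a union of two intervals, which binary search finds.

Build a balanced binary tree over the columns, directed downwards with darts of length zero. Join its $j$th leaf to the sink of column $j$ by a dart of length $\mu_j$. For each row $i$ and each of the $O(\log n)$ values $x=0,1,2,4,\ldots$, cover $\{j:B_{ij}\le x\}$ exactly by $O(\log q)$ subtrees. Join the source of row $i$ to their roots by darts of length $x$. The distance from $i$ to $j$ is then $\mu_j$ plus the least such $x\ge B_{ij}$, which lies in $[A_{ij},2A_{ij}]$.
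\end{proof}

We recover exact distances by repeatedly moving the prices halfway towards the approximate distances. For non-negative lengths, passing from approximate to exact distances by reweighting goes back to Klein and Subramanian~\cite{KS}.

\begin{Lem}\label{lem:top}
In $N\log^{O(1)}n$ time we can find all distances from $s$ in $K$, or decide that $K$ has a negative cycle. The exponent does not depend on $C$.
\end{Lem}
\begin{proof}
Let $p$ be given by Lemma~\ref{lem:prices} on the regions, and be zero elsewhere. Then $l_p\ge0$ on all block darts. Let $W=n^{O(1)}$ bound all $|l|$ and all initial $|l_p|$ in $K$. Repeat the following $R$ times, where $R=O(\log n)$ satisfies $2^R>2NW$.
\begin{enumerate}
\item Form a graph $\tilde K$ from the explicit darts, with lengths $l_p$, and from the graphs of Lemma~\ref{lem:sparse} for the blocks, with entries $l_p$. Identify their sources and sinks with the corresponding boundary vertices.
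\item Apply Lemma~\ref{lem:general} to $\tilde K$ and $s$. If it finds a negative cycle, report that $K$ has one. Otherwise, let $\delta$ be the distances.
\item Replace $p$ by $p'=p+\delta/2$.
\end{enumerate}
A walk in $\tilde K$ between boundary vertices gives a walk in $K$ of no greater reduced length. So a report in step~2 is correct.

For a block dart $(u,v)$ we have $\delta(v)\le\delta(u)+2l_p(u,v)$, and hence $l_{p'}(u,v)\ge0$. Thus Lemma~\ref{lem:sparse} applies again in the next iteration. For an explicit dart we have $\delta(v)\le\delta(u)+l_p(u,v)$, and hence $l_{p'}(u,v)\ge l_p(u,v)/2$.

If all $R$ iterations finish, every reduced length is therefore at least $-W2^{-R}$. Every simple path or cycle then has reduced length greater than $-1/2$. Cycle lengths are integers, so $K$ has no negative cycle.

In that case, let $D_p(v)=p(s)+d_K(s,v)-p(v)$ be the reduced distance. In each iteration $\delta(s)=0$ and $\delta(v)\ge D_p(v)$, so
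\[
D_{p'}(v)=D_p(v)-\delta(v)/2\le D_p(v)/2.
\]
Initially $D_p(v)\le NW$. At the end, therefore, $|D_p(v)|<1/2$, and $d_K(s,v)$ is the integer nearest to $p(v)-p(s)$.

After $i$ iterations all prices are multiples of $2^{-i}$, so we scale by $2^i$ before using the two lemmas. The price of $s$ never changes, $K$ is strongly connected, and all reduced lengths stay at least $-W$. Hence all prices stay bounded by $O(NW)$, and all numbers have $O(\log n)$ bits. Each $\tilde K$ has size $\Ot(N\log n)$, which gives the time bound.
\end{proof}
We now fix $C$ so large that $N\log^{O(1)}n=O(n)$.

\subsection{Single-source Inter-region Distances}\label{sec:final}
The source lies in no region. So a shortest path to a vertex of a region enters that region for the last time at a terminal of one of its fans.

For each fan, add its hub with a dart of length $d_G(s,x)$ to each terminal $x$. The graph stays planar, and the prices of the region stay feasible if the hub gets a sufficiently large price. Compute the distances from the hub by~\cite{HKRS}, and take the minimum over the $O(1)$ fans. This takes $O(n)$ time in total. Distances of at least $\Omega/2$ are reported as infinite.

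All four stages take linear time, and hence linear space. We have proved the following, with $C'=2C+1$.

\begin{theorem}\label{thm:main}
There are constants $c$ and $C'$ for which the following holds on a RAM with $w\ge\log n$ bits per word. Let $G$ be an $n$-vertex planar directed graph with integer lengths of absolute value at most $U$, where $U\le n^{O(1)}$ and $\log U\le w/(\log\log n)^c$. A deterministic algorithm computes the distances from a given source, or reports that $G$ has a negative cycle, in $O(n)$ time and space. The same holds if $G$ has, in addition, a given set of at most $n/\log^{C'}n$ arbitrary darts with polynomially bounded integer lengths.
\end{theorem}

\begin{Cor}
Under the same condition on the lengths, the $O(n)$ bound holds for graphs given with an embedding on an orientable surface of genus $g\le n/\log^{2C'+1}n$.
\end{Cor}
\begin{proof}
Replace every vertex by a cycle of length zero that follows its rotation. This preserves the genus and gives $O(n)$ vertices of bounded degree. Djidjev and Venkatesan~\cite{DV} find, in linear time, $O(\sqrt{gn})$ vertices whose removal leaves a planar graph. Declare the darts at these vertices exceptional.
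\end{proof}

\section{Concluding Remarks}\label{sec:concl}
We have shown that negative lengths cost only a constant factor in planar graphs, as long as the lengths are integers slightly shorter than a word. By the duality of Miller and Naor~\cite{MN}, feasible circulations in planar graphs can be found in linear time when the capacity bounds satisfy the same condition.

The statement one would like is $O(n)$ time for all real lengths, and we have not proved it. We also do not reach linear time for all polynomially bounded lengths when $w=\Theta(\log n)$. Condition~\eqref{eq:short} is used only inside regions, to store many numbers in a word. Section~\ref{sec:top} does not need it, and asks the regions for only a vanishing fraction of their boundary distances. Can these requests be answered in linear total time without packing?

\end{document}
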